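\documentclass[reqno,11pt]{amsart}
\usepackage{geometry,mathtools,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{THEalpha}{Theorem}
\renewcommand{\theTHEalpha}{\Alph{THEalpha}}
\newtheorem{The}{Theorem}[section]
\newtheorem{Cor}[The]{Corollary}
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Pro}[The]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[The]{Definition}
\newtheorem*{Question}{Question}
\newtheorem{Problem}{Problem}
\theoremstyle{remark}
\newtheorem{Rem}[The]{Remark}

\newcommand{\TT}{\mathbb{T}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\rS}{\mathrm{S}}
\newcommand{\dist}{\operatorname{dist}}
\def\leq{\leqslant}
\def\geq{\geqslant}
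\def\tilde{\widetilde}
\def\hat{\widehat}

\title[Local rigidity of one-ended groups of toral automorphisms]{Local rigidity of one-ended groups of toral automorphisms and of their isometric extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider finitely presented infinite groups of toral automorphisms that mix at a rate given by a power of the matrix norm. We prove that all small smooth perturbations of such an action are $C^\infty$-conjugate to affine actions if and only if the group has one end. For abelian groups this is the higher rank condition. The theorem also covers thin groups that contain no $\ZZ^2$, such as Zariski dense surface subgroups of $\Sp(4k,\ZZ)$, and it decides local rigidity for all finitely presented groups of units in rational division algebras. For undistorted groups we also describe all perturbations of the isometric extensions. The proof is a KAM scheme in which the connectedness of large spheres takes the place of the higher rank trick.
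\end{abstract}
\maketitle

\section{Introduction}

Let $\Gamma$ be a finitely generated subgroup of $\GL(d,\ZZ)$, and let $\rho$ be its action by automorphisms of $\TT^d=\RR^d/\ZZ^d$. An isometric toral extension of $\rho$ is an action of $\Gamma$ on $\TT^d\times\TT^q$ by maps
\begin{equation}\label{ext}
\mathcal T_{\gamma,\tau}(x,y)=(\gamma x,\;y+\tau_\gamma(x)\ \mathrm{mod}\ \ZZ^q),\qquad \tau_\gamma\in C^\infty(\TT^d,\RR^q).
\end{equation}
One can also couple $\rho$ with an action of $\Gamma$ by isometries of any closed Riemannian manifold. Our subject is the set of smooth actions of $\Gamma$ near $\rho$, or near one of these extensions. Two results on abelian groups are the starting point.

$\bullet$ For the action on the base there is the theorem of Damjanovi\'c and Katok.

\begin{The}[\cite{DK}]\label{thmDK}
Suppose that $\Gamma\cong\ZZ^2$ and that all its nontrivial elements are ergodic. Then, for some $l$, every smooth action sufficiently $C^l$-close to $\rho$ is $C^\infty$-conjugate to $\rho$.
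\end{The}

$\bullet$ Extensions were treated by Damjanovi\'c and Fayad \cite{DF} when the fiber rotations are Diophantine, and by Chen and Damjanovi\'c when they are rational. The core of the latter work is the following statement.

\begin{The}[{\cite[Theorem 3.1]{CD}}]
Let $\Gamma=\langle A,B\rangle$ be as in Theorem~\ref{thmDK}. Let two commuting smooth maps of $\TT^d\times\TT^q$ be close to $A\times id$ and $B\times id$ in a high enough $C^l$ topology. Assume that each of them sends every nearly horizontal $d$-torus to a torus which meets it. Then the pair is $C^\infty$-conjugate to $(A\times id,B\times id)$.
\end{The}

Both proofs rest on the higher rank trick, which uses a second automorphism, commuting with the first, to move an obstruction off to infinity. For $\Gamma\cong\ZZ$ there is no rigidity. At the opposite extreme, rigidity holds for higher rank lattices. Very little is known about the other subgroups of $\GL(d,\ZZ)$.

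\begin{Question}
Which property of $\Gamma$ is responsible for the local rigidity of $\rho$ and of its isometric extensions?
\end{Question}

We answer this question for finitely presented groups that mix at a power rate. The relevant property is that $\Gamma$ has \emph{one end}. It is necessary and sufficient, and it requires neither commuting elements nor property (T).

\subsection{Background on rigidity for smooth actions}
We refer to \cite{Fi} for a survey. Deformation rigidity and local rigidity of the standard action of $\mathrm{SL}(d,\ZZ)$, $d\geq3$, go back to Hurder \cite{Hu} and to Katok, Lewis and Zimmer \cite{KLZ}. Hurder also deformed the standard action of $\mathrm{SL}(2,\ZZ)$. Katok and Spatzier \cite{KS} treated higher rank abelian Anosov actions. Fisher and Margulis \cite{FM} treated quasi-affine actions of higher rank lattices, after work of Ni\c{t}ic\u{a} and T\"or\"ok on products \cite{NT}. The KAM method of \cite{DK} was carried over by Z.~J.~Wang to higher rank nilpotent groups of toral automorphisms \cite{W1} and to homogeneous actions \cite{W2}. All of these rigidity theorems use higher rank abelian subgroups or property (T).

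For surface groups there is Ghys's theorem on Fuchsian actions on the circle \cite{Gh}, but those actions preserve no volume. In symbolic dynamics, Chung and Jiang \cite{CJ} and Cohen \cite{Co} showed that one-endedness governs the rigidity of continuous cocycles over full shifts. That is the closest precedent we know for the role that ends play below. We are not aware of an earlier local rigidity theorem for the linear action of a thin Zariski dense word hyperbolic group.

\subsection{The main results}
Write $\gamma^*=(\gamma^T)^{-1}$ for the dual of $\gamma$, and $\|\gamma\|$ for its operator norm.

\begin{defn}
The group $\Gamma$ is \emph{power mixing} if there are $c,\kappa>0$ such that
\begin{equation}\tag{PM}\label{PM}
|n|\cdot|\gamma^*n|\geq c\,\|\gamma\|^{\kappa}\qquad\text{for all }\gamma\in\Gamma,\ n\in\ZZ^d\setminus\{0\}.
\end{equation}
It is \emph{undistorted} if the word length of $\gamma$ is at most $C(1+\log\|\gamma\|)$.
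\end{defn}

Condition \eqref{PM} says that correlations of H\"older functions decay like a power of $\|\gamma\|$. The groups in Theorem~\ref{thmDK} are power mixing and undistorted, see \cite{KK} and \cite[Lemma 2.4]{CD}.

\begin{defn}
An infinite finitely generated group has \emph{one end} if the complement of any finite set in its Cayley graph has exactly one infinite component.
\end{defn}

Thus $\ZZ^k$ has one end exactly when $k\geq2$. Fundamental groups of closed aspherical manifolds of dimension at least two have one end, while free groups and $\mathrm{SL}(2,\ZZ)$ do not. Distances between actions are measured on a finite generating set.

\begin{THEalpha}\label{A}
Let $\Gamma\subset\GL(d,\ZZ)$ be infinite, finitely presented and power mixing.
\begin{enumerate}
\item[(i)] If $\Gamma$ has one end, there are $l$ and $\varepsilon>0$ such that every $C^\infty$ action $\alpha$ of $\Gamma$ on $\TT^d$ with $\dist_{C^l}(\alpha,\rho)<\varepsilon$ is $C^\infty$-conjugate to an affine action $x\mapsto\gamma x+t_\gamma$.
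\item[(ii)] If $\Gamma$ has more than one end, there is a smooth family of actions $\alpha_\lambda$ with $\alpha_0=\rho$ such that no $\alpha_\lambda$ with $\lambda\ne0$ is $C^1$-conjugate to an affine action.
\end{enumerate}
\end{THEalpha}

\begin{Rem}
The conjugacy in (i) is close to the identity. Affine actions near $\rho$ correspond to small cocycles with values in $\RR^d$, and coboundaries are removed by translations. So the local deformations of $\rho$ are accounted for by the finite-dimensional space $H^1(\Gamma,\RR^d)$. When this space vanishes, $\alpha$ is conjugate to $\rho$ itself. This happens for $\ZZ^2$, which gives Theorem~\ref{thmDK} again, and it happens whenever $-I\in\Gamma$. Note that adjoining $-I$ to $\Gamma$ does not affect the hypotheses.
\end{Rem}

Rigidity passes to larger groups, which need not be power mixing or finitely presented.

\begin{Cor}\label{cor}
Let $\Gamma$ be as in Theorem~\ref{A}(i). Let $\Gamma'\subset\GL(d,\ZZ)$ be generated by $\Gamma$ and finitely many elements $\omega$ for which $\omega\Gamma\omega^{-1}\cap\Gamma$ is infinite. Then the conclusion of Theorem~\ref{A}(i) holds for $\Gamma'$.
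\end{Cor}

The next result gives two large families of examples.

\begin{THEalpha}\label{B}
Let $\Gamma$ be one of the following infinite groups.
\begin{enumerate}
\item[(i)] A finitely presented group of units of an order $\mathcal O$ in a finite-dimensional division algebra $D$ over $\QQ$, acting on $(D\otimes\RR)/\mathcal O$ by left multiplication.
\item[(ii)] A subgroup of $\Sp(2g,\ZZ)$ that is Anosov with respect to the stabilizer of a Lagrangian, acting on $\TT^{2g}$.
\end{enumerate}
Then $\Gamma$ is power mixing, and in case (ii) it is undistorted. Hence its action is locally rigid up to affine deformations if and only if $\Gamma$ has one end.
\end{THEalpha}

\begin{Rem}
When $D$ is a number field, (i) is the irreducible case of \cite{DK}. Quaternion algebras give cocompact arithmetic Kleinian groups, in which every finitely generated subgroup is finitely presented \cite{Sc}. So all these subgroups are covered, including the surface subgroups of \cite{KM}. If $D\otimes\RR$ has a factor equal to Hamilton's quaternions, no element of reduced norm one acts as an Anosov map.

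For (ii), maximal representations of closed surface groups are Anosov \cite{BILW}, and Audibert \cite{Au} constructed Zariski dense ones with image in $\Sp(4k,\ZZ)$. If $\Gamma$ is such an image, the standard action of the thin group $\pm\Gamma$ on $\TT^{4k}$ is locally rigid in the strict sense.
\end{Rem}

\subsubsection{Isometric extensions}
Here no condition is put on the perturbation, and the fiber is arbitrary.

\begin{THEalpha}\label{C}
Let $\Gamma$ be finitely presented, one-ended, power mixing and undistorted. Let $\beta$ be an action of $\Gamma$ by isometries of a closed connected Riemannian manifold $N$. There is $l$ such that every $C^\infty$ action on $\TT^d\times N$ sufficiently $C^l$-close to $\rho\times\beta$ is $C^\infty$-conjugate to an action of the form
\begin{equation}\label{skew}
(x,y)\longmapsto\big(\gamma x+t_\gamma(y),\ \beta'(\gamma)y\big),
\end{equation}
where $\beta'$ is a smooth action on $N$ and $t_\gamma\in C^\infty(N,\TT^d)$. The same holds near every extension \eqref{ext}. If $-I\in\Gamma$ and $\beta(-I)=id$, the perturbations of $\rho\times\beta$ are conjugate to direct products $\rho\times\beta'$.
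\end{THEalpha}

\subsection{Strategy of the proof}
Consider an infinitesimal perturbation and fix a frequency $n\neq0$. Its Fourier coefficients along the orbit of $n$ form a closed $1$-form on the Cayley graph of $\Gamma$. This form is very small wherever $\gamma^*n$ is large. If $\Gamma$ has one end, its primitive has a single limit at infinity, and this limit is the $n$-th coefficient of the conjugacy.

For an actual perturbation the form is closed only up to quadratic errors. One could add these errors over a disc spanning a long loop, but we have no control of the area. We use instead the fact that two words with the same value in $\Gamma$ give exactly the same diffeomorphism. The quadratic error is then polynomial in the norms of the matrices involved (Section~\ref{S4}). Since $\Gamma$ is finitely presented, it has connected spheres on which $\|\gamma\|$ is polynomial in the frequency cutoff. On such a sphere the primitive is almost constant.

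The two estimates that the KAM scheme needs come from different sources. As in \cite{DK,CD}, we define the approximate solution by summing along the powers of one ergodic element, forwards or backwards according to $n$. This controls its high derivatives. The connected sphere shows that the same vector field solves the equations of all generators, up to an error that is small in $C^0$ (Section~\ref{S5}). No tame splitting is constructed. The averages over $\TT^d$ are absorbed into a model which changes at every step.

\subsection{Further discussion}
Our results are limited to tori, and they leave open the problems on nilmanifolds posed in \cite{CD}. They also leave open the role of our two standing hypotheses.

\begin{Problem}
Is the standard action of a Zariski dense surface subgroup of $\mathrm{SL}(3,\ZZ)$ locally rigid up to affine deformations? Theorem~\ref{B} does not apply to these groups.
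\end{Problem}

\begin{Problem}
Does Theorem~\ref{A}(i) hold for groups that are only finitely generated? What is the least possible $l$ for a surface group?
\end{Problem}

\subsection{Organization of the paper}
Section~\ref{S2} collects the facts we need on groups and on calculus. Section~\ref{S3} reduces the rigidity statements to Theorem~\ref{main}, which is proved in Sections~\ref{S4}--\ref{S6}. Section~\ref{S7} derives the main results.

\subsection{Notation}
We put $e(t)=\exp(2\pi it)$. For a vector field, $\|X\|_r$ is the $C^r$ norm. For a diffeomorphism, $\|f\|_r$ is the largest sup norm of its covariant derivatives of orders $1,\dots,r$. The uniform distance between maps is $d_0$. Constants $C$ and $c$ may change from line to line, and $C_r$ may also depend on $r$.

\section{Preliminaries}\label{S2}

\subsection{An ergodic element}
Let $\Gamma$ be infinite, finitely generated and power mixing. By \eqref{PM}, every nonzero integer vector has a finite stabilizer. So an element of infinite order has no root of unity as an eigenvalue, that is, it is ergodic. Such elements exist, because torsion subgroups of $\GL(d,\ZZ)$ are finite. We fix one and call it $A$. By Kronecker's theorem both $A$ and $A^{-1}$ have spectral radius greater than one, so
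\begin{equation}\label{growth}
ce^{c|j|}\leq\|A^j\|\leq Ce^{C|j|}.
\end{equation}

\begin{Lem}\label{dir}
To each $n\in\ZZ^d\setminus\{0\}$ one can assign $a=a(n)=a(-n)\in\{A,A^{-1}\}$ so that
\[
|(a^*)^in|\leq C(1+j)^{2d}\,|(a^*)^jn|\qquad\text{for }0\leq i\leq j.
\]
\end{Lem}

\begin{proof}
Split $n$ into its stable, central and unstable components for $A^*$. Take $a=A^{-1}$ if the stable one is the largest, and $a=A$ otherwise. Then $|n|\leq C(1+j)^d|(a^*)^jn|$. Looking at the three components separately also gives $|(a^*)^in|\leq C(1+j)^d(|n|+|(a^*)^jn|)$.
\end{proof}

\subsection{Large spheres in one-ended groups}
Fix a finite symmetric generating set $S$ containing $A$. The edges of the Cayley graph join $\gamma$ to $s\gamma$ for $s\in S$. Norms of adjacent vertices differ by a bounded factor. The parity argument in the next proof is standard, see Tim\'ar \cite{Ti}.

\begin{Lem}\label{sphere}
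Let $\Gamma$ be finitely presented, one-ended and power mixing. There is $C_1$ such that, for every large $\Lambda$, one can find a positive integer $J\leq C_1\log\Lambda$ and a connected subgraph $\Sigma$ with the following properties.
\begin{enumerate}
\item[(a)] $\Sigma$ contains $A^J$, $A^{-J}$ and $A^Js$ for all $s\in S$.
\item[(b)] $|\gamma^*n|>\Lambda$ whenever $\gamma\in\Sigma$ and $0<|n|\leq\Lambda^2$.
\item[(c)] Every $\gamma\in\Sigma$ is joined to the identity by a path whose vertices have norm at most $\Lambda^{C_1}$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $T$ be large. Let $K$ be the component of the identity in the finite graph spanned by $\{\|\gamma\|\leq T\}$, and let $U$ be the unique infinite component of the complement of $K$. Denote by $\partial$ the set of edges leaving $U$. Each of them joins a vertex of $K$ to a vertex of norm greater than $T$.

Fix a finite presentation, and call the closed paths labelled by its relators \emph{basic cycles}. They have bounded length and generate all cycles modulo $2$. Suppose that $\partial$ is a disjoint union of nonempty sets $\partial_1,\partial_2$, and that no basic cycle meets both. Every cycle crosses $\partial$ an even number of times. Hence every basic cycle, and therefore every cycle, crosses $\partial_1$ an even number of times. But $K$ and $U$ are connected, so some cycle crosses $\partial_1$ once and $\partial_2$ once. This is a contradiction. It follows that the union $\Sigma_0$ of $\partial$ and of the basic cycles meeting $\partial$ is connected. Its vertices have norm between $T/C$ and $CT$.

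Now consider the finitely many rays $j\mapsto A^{\pm j}s$, $j\geq0$, with $s\in S\cup\{1\}$. Each starts in $K$. Let $j_0$ be the last index at which a given ray lies in $K$. The rest of the ray lies in $U$, so its edge from $j_0$ to $j_0+1$ belongs to $\partial$. By \eqref{growth} we have $c\log T\leq j_0\leq C\log T$, and all later vertices of the ray have norm at least $T^{c}$. Choose an integer $J\leq C\log T$ larger than all the indices $j_0$. Let $\Sigma$ be the union of $\Sigma_0$ and the segments $[j_0,J]$ of the rays.

Then (a) holds, $K\cup\Sigma$ is connected, and $T^c\leq\|\gamma\|\leq T^C$ on $\Sigma$. Take for $T$ a fixed large power of $\Lambda$. Then (b) follows from \eqref{PM}, and (c) is clear.
\end{proof}

\subsection{Smoothing operators and calculus}
Let $N$ be a closed connected Riemannian manifold, possibly a point, and give $M=\TT^d\times N$ the product metric. For a vector field $X$ on $M$ put $\E(X)(z)=\exp_zX(z)$. Every map that is $C^0$-close to the identity equals $\E(X)$ for a unique small $X$.

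We use the following standard facts \cite{Ha}. The $C^r$ norms satisfy the interpolation inequalities. There are linear smoothing operators $\rS_T$ on vector fields with
\begin{equation}\label{smooth}
\|\rS_TX\|_r\leq C_rT^r\|X\|_0,\qquad\|X-\rS_TX\|_0\leq C_rT^{-r}\|X\|_r .
\end{equation}
For diffeomorphisms that are bounded in $C^1$ together with their inverses,
\begin{equation}\label{tame}
\|f\circ g\|_r\leq C_r(1+\|f\|_r+\|g\|_r),\qquad\|f^{-1}\|_r\leq C_r(1+\|f\|_r).
\end{equation}
Similarly, for $C^1$-small $X$, the quantities $1+\|X\|_r$ and $1+\|\E(X)\|_r$ are comparable.

Write $g^*X=(Dg)^{-1}X\circ g$ for the pull-back of a vector field. Taylor's formula in normal coordinates gives the next lemma.

\begin{Lem}\label{taylor}
If $\eta=\sum_{i=1}^k\|X_i\|_1$ is small enough, then
\[
d_0\Big(\E(X_k)\circ\dots\circ\E(X_1),\ \E\Big(\sum_iX_i\Big)\Big)\leq C\eta^2,\qquad d_0\big(\E(X_1)^{-1},\E(-X_1)\big)\leq C\eta^2,
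\]
with $C$ independent of $k$. If $\|g^{\pm1}\|_2\leq L$, where $L\geq1$, and $L\|X\|_0$ is small enough, then
\[
d_0\big(g^{-1}\circ\E(X)\circ g,\ \E(g^*X)\big)\leq CL^2\|X\|_0^2 .
\]
\end{Lem}

\section{Skew-affine actions}\label{S3}

We first show that the extensions \eqref{ext} are products. For $\ZZ^2$ this is \cite[Proposition 3.1]{CD}. The proof displays our mechanism in its linear form.

\begin{Pro}\label{cocycle}
Let $\Gamma$ be finitely generated, one-ended and power mixing. Then every action \eqref{ext} is $C^\infty$-conjugate to the product of $\rho$ and an action by translations of $\TT^q$.
\end{Pro}

\begin{proof}
The identity $\tau_{\gamma\omega}=\tau_\gamma\circ\omega+\tau_\omega$ holds up to a constant. So for $n\neq0$,
\[
\hat\tau_{s\gamma}(n)-\hat\tau_\gamma(n)=\hat\tau_s(\gamma^*n),\qquad\hat\tau_{\gamma s}(n)=\hat\tau_s(n)+\hat\tau_\gamma(s^*n).
\]
The right side of the first identity is absolutely summable over all edges, since the stabilizer of $n$ is finite. As $\Gamma$ has one end, $\hat\tau_\gamma(n)$ converges to a limit $h_n$ when $\gamma\to\infty$. The second identity gives $h_n=\hat\tau_s(n)+h_{s^*n}$.

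Taking the limit along the powers of $a=a(n)$, we get $h_n=\sum_{j\geq0}\hat\tau_a((a^*)^jn)$. The frequencies in this sum are distinct and have norm at least $c|n|^{1/2}$. This follows from Lemma~\ref{dir} for $j\leq C\log|n|$, and from \eqref{PM} and \eqref{growth} for larger $j$. Hence $h=\sum h_ne(n\cdot x)$ is smooth, and $\tau_s+h\circ s-h$ is constant for each $s$. The conjugacy is $(x,y)\mapsto(x,y+h(x))$.
\end{proof}

A diffeomorphism $g$ of $M$ is \emph{skew-affine}, with linear part $\gamma$ and fiber part $b$, if
\[
g(x,y)=(\gamma x+t(y),\,b(y)).
\]
Equivalently, $g$ intertwines the translation by $v\in\TT^d$ with the translation by $\gamma v$, for all $v$. This condition is closed under uniform limits.

Expand vector fields on $M$ as $X=\sum_ne(n\cdot x)X_n(y)$, where each $X_n$ is a section of $(\RR^d\oplus TN)\otimes\CC$ over $N$. For skew-affine $g$, the derivative $Dg$ depends only on $y$, and
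\begin{equation}\label{mode}
(g^*X)_n(y)=e(m\cdot t(y))\,Dg(y)^{-1}X_m(b(y)),\qquad m=\gamma^*n .
\end{equation}
Also, for $C^1$-small $X$, the map $\E(X)$ is skew-affine with linear part $I$ if and only if $X=X_0$.

\begin{The}\label{main}
Let $\Gamma$ be finitely presented, one-ended and power mixing. Assume that $N$ is a point or that $\Gamma$ is undistorted. Let $\alpha_0$ be a skew-affine action on $M$ with linear part $\rho$ and isometric fiber part. There is $l$ such that every $C^\infty$ action $\alpha$ sufficiently $C^l$-close to $\alpha_0$ is $C^\infty$-conjugate to a skew-affine action with linear part $\rho$. The conjugacy can be made arbitrarily $C^1$-close to the identity by shrinking the neighborhood.
\end{The}

\section{The linearized conjugacy equations}\label{S4}

In Sections~\ref{S4}--\ref{S6} the hypotheses of Theorem~\ref{main} are in force. Put
\[
C_0=2\max_{s\in S}\|\alpha_0(s)\|_2,\qquad\theta=\frac1{100\,C_1},
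\]
with $C_1$ from Lemma~\ref{sphere}. A \emph{model} for an action $\alpha$ is a family of skew-affine maps $g_s$, $s\in S$, such that $g_s$ has linear part $s$, its fiber part is $e^\theta$-Lipschitz, $\|g_s^{\pm1}\|_2\leq C_0$, and
\[
\alpha(s)=g_s\circ\E(P_s)
\]
for small vector fields $P_s$. The maps $g_s$ are not required to satisfy any relation. We measure the error and the high norms by
\[
\delta=\max_s\|P_s\|_2,\qquad B_r=1+\max_s\big(\|\alpha(s)\|_r+\|g_s\|_r\big).
\]
By \eqref{tame}, $\|P_s\|_r\leq C_rB_r$.

Conjugation by $\E(h)$ changes $P_s$, to first order, into $P_s+g_s^*h-h$. The zero mode $(P_s)_0$ can be absorbed into the model. So the equations to be solved are
\begin{equation}\label{lin}
P_s+g_s^*h-h=(P_s)_0,\qquad s\in S.
\end{equation}

Fix a large $\Lambda$, and let $J$ and $\Sigma$ be given by Lemma~\ref{sphere}. The letter $\sigma$ denotes an exponent that depends only on $\Gamma$, $S$, $N$ and $C_0$. It will be increased finitely many times, and it never depends on $\Lambda$ or $r$. We assume throughout that $\delta\leq\Lambda^{-\sigma}$ for the final value of $\sigma$.

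For a word $w=s_k\cdots s_1$ in $S$, let $w_i=s_i\cdots s_1$ and define
\[
g_w=g_{s_k}\circ\dots\circ g_{s_1},\qquad P_w=\sum_{i=1}^kg_{w_{i-1}}^*P_{s_i}.
\]
Directly from the definition,
\begin{equation}\label{leftright}
P_{sw}=P_w+g_w^*P_s,\qquad P_{ws}=P_s+g_s^*P_w .
\end{equation}

\begin{Lem}\label{short}
There is an exponent $\sigma_0$ with the following property. Call a word $w$ \emph{short} if its length and all the norms $\|g_{w_i}^{\pm1}\|_2$ are at most $\Lambda^{\sigma_0}$. Then each $\gamma\in\Sigma$ is represented by a word $w(\gamma)$ such that $w(\gamma)$ and all $sw(\gamma)$, $s\in S$, are short. The words $A^J$, $A^{-J}$ and $A^Js$ are short, and $\Sigma$ has at most $\Lambda^{\sigma_0}$ vertices.
\end{Lem}

\begin{proof}
The number of integer matrices of norm at most $\Lambda^{C_1}$ is polynomial in $\Lambda$. This bounds the size of $\Sigma$. By the chain rule, words of length $O(\log\Lambda)$ are short for a suitable $\sigma_0$. This covers $A^{\pm J}$ and $A^Js$. It also covers the shortest words for elements of $\Sigma$ when $\Gamma$ is undistorted.

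If $N$ is a point, read $w(\gamma)$ from a simple path as in Lemma~\ref{sphere}(c). Its length is polynomial in $\Lambda$. The maps $g_{w_i}$ are affine, and their linear parts, and hence also the inverses of these, have norms polynomial in $\Lambda$.
\end{proof}

The next lemma is the only place where we use that $\alpha$ is an action.

\begin{Lem}\label{words}
If the short words $w,w'$ represent the same element of $\Gamma$, then
\[
\|(P_w-P_{w'})_n\|_0\leq\Lambda^\sigma\delta^2\qquad\text{for all }n\ne0 .
\]
\end{Lem}

\begin{proof}
We have $\alpha(w)=g_w\circ G$, where
\[
G=F_k\circ\dots\circ F_1,\qquad F_i=g_{w_{i-1}}^{-1}\circ\E(P_{s_i})\circ g_{w_{i-1}}.
\]
Put $X_i=g_{w_{i-1}}^*P_{s_i}$. Since $w$ is short, $\sum_i\|X_i\|_1\leq\Lambda^\sigma\delta$, which is small. By Lemma~\ref{taylor}, each $F_i$ is within $\Lambda^\sigma\delta^2$ of $\E(X_i)$. The product of the Lipschitz constants of the maps $\E(X_i)$ is bounded, so these errors simply add up. Applying Lemma~\ref{taylor} again, we obtain $d_0(G,\E(P_w))\leq\Lambda^\sigma\delta^2$.

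The same holds for $w'$, with a map $G'$. The equality $\alpha(w)=\alpha(w')$ gives
\[
g_{w'}^{-1}\circ g_w=G'\circ G^{-1}=\E(K),\qquad\|K-(P_{w'}-P_w)\|_0\leq\Lambda^\sigma\delta^2 .
\]
The map on the left is skew-affine with linear part $I$, so it commutes with the translations of $\TT^d$. Hence $K$ is translation invariant, that is, $K_n=0$ for $n\neq0$.
\end{proof}

\section{Approximate solution of the linearized equations}\label{S5}

Let $r\geq20d$ be an integer. In this section we assume
\begin{equation}\tag{$\mathrm H_r$}\label{H}
\Lambda\geq\Lambda(r),\qquad\delta\leq\Lambda^{-\sigma},\qquad B_{r+1}\leq\Lambda^{4r/5},
\end{equation}
where $\Lambda(r)$ is large enough to absorb the constants that depend on $r$. Interpolating with the bound on $B_1$, we get
\begin{equation}\label{interp}
B_k\leq C_r\Lambda^{k-1}\qquad\text{for }1\leq k\leq r+1.
\end{equation}
Integration by parts in $x$ gives
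\begin{equation}\label{tail}
\sum_{|m|>\Lambda}\|(P_s)_m\|_0\leq C_r\Lambda^{d-r}B_r\leq\Lambda^{\sigma-r/5}.
\end{equation}
We write $O(\ast)$ for any term whose $C^0$ norm is at most $\Lambda^\sigma(\delta^2+\Lambda^{-r/20})$.

\subsection{Construction}
Let $\Pi$ be the projection to the modes $|m|\leq\Lambda$. Define a real vector field $h$ by $h_0=0$ and
\begin{equation}\label{defh}
h_n=\sum_{j=0}^{J-1}\big((g_a^j)^*\,\Pi P_a\big)_n,\qquad a=a(n),\quad n\neq0 .
\end{equation}

\begin{Pro}\label{high}
We have $h_n=0$ for $|n|>\Lambda^{1.01}$, and
\[
\|h\|_0\leq\Lambda^\sigma\delta,\qquad\|h\|_r\leq\Lambda^{\sigma+1.03\,r}.
\]
\end{Pro}

\begin{proof}
By \eqref{mode}, the $j$-th term of \eqref{defh} vanishes unless $|(a^*)^jn|\leq\Lambda$. In that case Lemma~\ref{dir} shows that all the frequencies $(a^*)^in$, $0\leq i\leq j$, have norm at most $C(1+J)^{2d}\Lambda\leq\Lambda^{1.01}$. This proves the first claim. Each term has norm at most $C_0^J\delta$, which gives the $C^0$ bound.

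For the $C^r$ bound put $\mu=\Lambda^{1.02}$. For a section $Y$ over $N$ let
\[
[Y]=\sum_{k=0}^r\mu^{-k}\|\nabla^kY\|_0 .
\]
Consider \eqref{mode} for $g=g_a$ and $|m|\leq\Lambda^{1.01}$, and differentiate it $k\leq r$ times. The term in which $X_m$ is differentiated $k$ times is at most $C_0e^{\theta k}\|\nabla^kX_m\|_0$. By \eqref{interp}, the derivatives of order $i\leq r$ of $e(m\cdot t)$, of $(Dg)^{-1}$ and of $Db$ are at most $C_r\Lambda^{1.01\,i}$. So every other term is at most $C_r\Lambda^{1.01(k-k')}\|\nabla^{k'}X_m\|_0$ for some $k'<k$. Consequently
\[
[(g^*X)_n]\leq\big(C_0e^{\theta r}+C_r\Lambda^{-0.01}\big)[X_m]\leq2C_0e^{\theta r}\,[X_m].
\]
We apply this at most $J$ times, starting from $[(P_a)_m]\leq C_r$. Since $J\leq C_1\log\Lambda$, we have $(2C_0)^J\leq\Lambda^\sigma$ and $e^{\theta rJ}\leq\Lambda^{r/100}$. Hence $[h_n]\leq\Lambda^{\sigma+r/100}$. Each derivative of $e(n\cdot x)h_n(y)$ now costs at most a factor $\mu$, and the number of modes is polynomial in $\Lambda$.
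\end{proof}

\subsection{The error}
The field $h$ was built from $A$ and $A^{-1}$ alone. One-endedness makes it work for all the generators.

\begin{Pro}\label{low}
For every $s\in S$ we have $P_s+g_s^*h-h=(P_s)_0+O(\ast)$.
\end{Pro}

\begin{proof}
Let $0<|n|\leq\Lambda^2$, and let $\gamma$, $s\gamma$ be adjacent vertices of $\Sigma$. By Lemma~\ref{words} and \eqref{leftright},
\[
(P_{w(s\gamma)})_n=(P_{w(\gamma)})_n+(g_{w(\gamma)}^*P_s)_n+O(\ast).
\]
By \eqref{mode}, the second term on the right is at most $\Lambda^{\sigma_0}\|(P_s)_{\gamma^*n}\|_0$. Lemma~\ref{sphere}(b) gives $|\gamma^*n|>\Lambda$, so this term is $O(\ast)$ by \eqref{tail}.

The graph $\Sigma$ is connected and has at most $\Lambda^{\sigma_0}$ vertices. Hence $(P_w)_n$ is the same, up to $O(\ast)$, for all short words $w$ representing elements of $\Sigma$. Put $V=P_{A^J}$. By Lemma~\ref{sphere}(a),
\begin{equation}\label{two}
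(P_{A^{-J}})_n=V_n+O(\ast),\qquad(P_{A^Js})_n=V_n+O(\ast)\qquad(0<|n|\leq\Lambda^2).
\end{equation}
By \eqref{tail}, removing $\Pi$ from \eqref{defh} changes $h_n$ by $O(\ast)$, and it turns $h_n$ into $(P_{a^J})_n$. So the first identity in \eqref{two} gives $h_n=V_n+O(\ast)$, whichever value $a(n)$ takes. By \eqref{leftright}, the second identity says that $(P_s+g_s^*V-V)_n=O(\ast)$.

If $0<|n|\leq\Lambda^{3/2}$, then $|s^*n|\leq\Lambda^2$ as well. We may therefore replace $V$ by $h$ and get $(P_s+g_s^*h-h)_n=O(\ast)$. There are polynomially many such modes. If $n=0$ or $|n|>\Lambda^{3/2}$, then $h_n=(g_s^*h)_n=0$ by Proposition~\ref{high}. The modes of $P_s$ with $|n|>\Lambda^{3/2}$ add up to $O(\ast)$ by \eqref{tail}.
\end{proof}

\section{The KAM scheme and proof of Theorem \ref{main}}\label{S6}

\subsection{The inductive step}
Given an action $\alpha$ with a model $(g_s)$, and $\Lambda$, define
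\[
\tilde h=\rS_{\Lambda^{1.1}}h,\qquad H=\E(\tilde h),\qquad\alpha'=H\circ\alpha\circ H^{-1},\qquad g_s'=g_s\circ\E((P_s)_0).
\]
These objects do not depend on $r$. The maps $g'_s$ are skew-affine, and they and their inverses are within $C\delta$ of $g_s^{\pm1}$ in $C^1$. Their $C^2$ norms exceed those of $g_s^{\pm1}$ by at most $C\delta$. Define $P_s'$ by $\alpha'(s)=g'_s\circ\E(P'_s)$, and let $\delta'$ and $B'_p$ be the corresponding norms.

\begin{Pro}\label{step}
Assume \eqref{H}. Then $H$ is a diffeomorphism, and for all $p\geq1$,
\begin{gather}
\|\tilde h\|_p\leq C_p\Lambda^{\sigma+1.1p}\,\delta,\qquad B'_p\leq C_p\big(B_p+\Lambda^{1.1p}\big),\label{est1}\\
\delta'\leq\Lambda^\sigma\big(\delta^{9/5}+\Lambda^{-r/25}\big).\label{est2}
\end{gather}
\end{Pro}

\begin{proof}
The bound on $\tilde h$ follows from \eqref{smooth} and Proposition~\ref{high}. In particular $\|\tilde h\|_2$ is small, so $H$ is a diffeomorphism. Since $\|h\|_0\leq1$, we also have $\|\tilde h\|_p\leq C_p\Lambda^{1.1p}$. The bound on $B_p'$ then follows from \eqref{tame}.

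Next,
\[
\|h-\tilde h\|_0\leq C_r\Lambda^{-1.1r}\Lambda^{\sigma+1.03r},
\]
so $h-\tilde h=O(\ast)$. Write
\[
\alpha'(s)=g_s\circ(g_s^{-1}\circ H\circ g_s)\circ\E(P_s)\circ H^{-1}.
\]
By Lemma~\ref{taylor} and Proposition~\ref{low}, the product of the last three factors equals
\[
\E\big(g_s^*\tilde h+P_s-\tilde h+O(\ast)\big)=\E\big((P_s)_0+O(\ast)\big).
\]
Hence $P'_s=O(\ast)$. By \eqref{interp} and \eqref{est1}, $\|P_s'\|_{20}\leq C_r\Lambda^{22}$. Finally,
\[
\|P'_s\|_2\leq C\|P_s'\|_0^{9/10}\|P'_s\|_{20}^{1/10},
\]
which gives \eqref{est2}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Fix the final value of $\sigma$, taken to be an integer with $\sigma\geq d$. Put
\[
\nu_0=10\sigma,\qquad r_0=50\nu_0,\qquad l=r_0+1,\qquad\Lambda_{k+1}=\Lambda_k^{3/2}.
\]
Start with the model $g_s=\alpha_0(s)$. Choose $\Lambda_0$ large, and then take $\alpha$ so $C^l$-close to $\alpha_0$ that the inequalities
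\begin{equation}\label{ind}
\delta^{(k)}\leq\Lambda_k^{-\nu_0},\qquad B^{(k)}_{r_0+1}\leq\Lambda_k^{4r_0/5}
\end{equation}
hold for $k=0$. At stage $k$ we apply Proposition~\ref{step} with $\Lambda=\Lambda_k$. This produces a diffeomorphism $H_k=\E(\tilde h_k)$, an action $\alpha^{(k+1)}$ and maps $g_s^{(k+1)}$.

\smallskip
\noindent\textbf{(I) The iteration continues.}
Suppose that $\delta^{(k)}\leq\Lambda_k^{-\nu}$ for some $\nu\geq\nu_0$, and that \eqref{H} holds at stage $k$ for some $r\geq50\nu$. Then \eqref{est2} gives
\begin{equation}\label{gain}
\delta^{(k+1)}\leq2\Lambda_k^{-1.7\nu}\leq\Lambda_{k+1}^{-1.1\nu}.
\end{equation}
By \eqref{est1} and \eqref{ind},
\[
B^{(k+1)}_{r_0+1}\leq C\big(\Lambda_k^{4r_0/5}+\Lambda_k^{1.1(r_0+1)}\big)\leq\Lambda_k^{1.2r_0}=\Lambda_{k+1}^{4r_0/5}.
\]
So \eqref{ind} passes from $k$ to $k+1$. The sum $\sum_k\delta^{(k)}$ is as small as we wish. Therefore the bounds involving $C_0$ and $\theta$ persist, and $(g_s^{(k)})$ is a model at every stage.

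\smallskip
\noindent\textbf{(II) Convergence in $C^\infty$.}
Fix any $r\geq r_0$. Iterating \eqref{est1} gives
\[
B^{(k)}_{r+1}\leq C_r^{\,k}\big(B^{(0)}_{r+1}+k\,\Lambda_{k-1}^{1.1(r+1)}\big).
\]
This is at most $\Lambda_k^{4r/5}$ for all large $k$. Thus \eqref{H} holds at all late stages. By \eqref{gain}, if $\delta^{(k)}\leq\Lambda_k^{-\nu}$ for all large $k$, then the same is true with $1.1\nu$ in place of $\nu$. Hence $\delta^{(k)}=O(\Lambda_k^{-\nu})$ for every $\nu$.

By \eqref{est1}, the series $\sum_k\|\tilde h_k\|_p$ converges for every $p$. For $p=1$ its sum is small when $\Lambda_0$ is large. So $H_k\circ\dots\circ H_0$ converges in $C^\infty$ to a diffeomorphism $H_\infty$ that is $C^1$-close to the identity. Since $\delta^{(k)}\to0$, each map $H_\infty\circ\alpha(s)\circ H_\infty^{-1}$ is the uniform limit of the maps $g_s^{(k)}$. It is therefore skew-affine with linear part $s$.\qed

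\section{Proofs of Theorems \ref{A}, \ref{B} and \ref{C}}\label{S7}

\subsection{Proof of Theorem \ref{A}}
Part (i) is Theorem~\ref{main} when $N$ is a point.

For part (ii) we use the classical bending construction. By Stallings' theorem \cite{St}, $\Gamma$ is either an HNN extension over a finite subgroup $F$, or an amalgam $\Gamma_1*_F\Gamma_2$ with $F$ finite and $\Gamma_i\neq F$. Let $\psi_\lambda$ be the flow of an $F$-invariant vector field $Y$ on $\TT^d$. If an action is $C^1$-conjugate to an affine one, its Jacobian around every periodic orbit has absolute value one. We shall choose $Y$ so that this fails.

In the HNN case let $\gamma$ be the stable letter, conjugating $F$ to another subgroup of the vertex group. Let $\alpha_\lambda$ agree with $\rho$ on the vertex group, and put $\alpha_\lambda(\gamma)=\gamma\circ\psi_\lambda$. This defines an action because $\psi_\lambda$ commutes with $F$. Choose $Y$ with $Y(x)=x$ near $0$. The Jacobian of $\alpha_\lambda(\gamma)$ at its fixed point $0$ then has absolute value $e^{\lambda d}$.

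In the amalgam case let $\alpha_\lambda=\rho$ on $\Gamma_1$ and $\alpha_\lambda=\psi_\lambda\rho\psi_\lambda^{-1}$ on $\Gamma_2$. Choose $\gamma_i\in\Gamma_i\setminus F$ and put $\gamma=\gamma_1\gamma_2$. By the normal form theorem, $\gamma^j\notin\Gamma_2$ for $j\neq0$. In particular $\gamma$ has infinite order, so it is ergodic.

Consider the equations
\[
(\gamma^j)^Tn=\omega^Tn,\qquad j\in\ZZ,\quad\omega\in F\cup F\gamma_2,\quad(j,\omega)\neq(0,1).
\]
Each of them defines a proper subspace. If one has an integer solution with $0<|n|\leq R$, then $|j|\leq C\log R$, by \eqref{PM} and the exponential growth of $\|\gamma^j\|$. So only $O(R^{d-1}\log R)$ integer vectors of norm at most $R$ solve any of them. Fix $n\ne0$ which solves none, and put
\[
u(x)=\sum_{f\in F}e(n\cdot fx).
\]
The Fourier coefficients of $u\circ\gamma_2-u$ along the orbit $\{(\gamma^j)^Tn\}$ add up to $-1$. Hence this function is not a smooth coboundary over $\gamma$.

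Veech \cite{Ve} proved that a smooth function whose sums over all periodic orbits of an ergodic toral automorphism vanish is a smooth coboundary. So, after replacing $u$ by its real or imaginary part, we find a periodic orbit $O$ of $\gamma$ with
\[
\sum_{p\in O}\big(u(\gamma_2p)-u(p)\big)\neq0 .
\]
Choose $Y$ with $Y(p)=0$ and $DY(p)=u(p)I$ at every point $p$ of the finite set $F(O\cup\gamma_2O)$. Since $u$ is $F$-invariant, averaging over $F$ preserves these conditions. Then $O$ is a periodic orbit of $\alpha_\lambda(\gamma)=\gamma_1\psi_\lambda\gamma_2\psi_\lambda^{-1}$. The logarithm of the absolute Jacobian around $O$ is $\lambda d$ times the sum above, so it is nonzero for $\lambda\neq0$.\qed

\begin{proof}[Proof of Corollary \ref{cor}]
By Theorem~\ref{A}(i) we may assume that the perturbation $\alpha$ is affine on $\Gamma$. Let $\omega$ be one of the additional generators. There is an element $\gamma\in\Gamma$ of infinite order with $\omega\gamma\omega^{-1}\in\Gamma$. Then $\alpha(\omega)$ conjugates two affine maps with ergodic linear parts. Each of them is conjugate to its linear part by a translation. A topological conjugacy between ergodic toral automorphisms is affine \cite{AP}. So $\alpha(\omega)$ is affine, and its linear part is $\omega$ by homotopy.
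\end{proof}

\subsection{Proof of Theorem \ref{B}}
(i) Let $d=\dim_\QQ D$. The characters of the torus are $x\mapsto e(\mathrm{Tr}(nx))$, where $n$ ranges over the lattice in $D$ dual to $\mathcal O$. In this description $\gamma^*n=n\gamma^{-1}$. If $n\neq0$ and $m=\gamma^*n$, then $\gamma=m^{-1}n$. Multiplication by $m$ is an invertible rational matrix with bounded denominators, so $|m^{-1}|\leq C|m|^{d-1}$ by Cramer's rule. Thus $\|\gamma\|\leq C(|n||m|)^d$, which is \eqref{PM}.

(ii) The group $\Gamma$ is word hyperbolic, hence finitely presented. The Anosov property \cite{GW,BPS} provides, along every bi-infinite geodesic $(\gamma_i)$ of the Cayley graph, a uniformly dominated splitting of $\RR^{2g}$ into two Lagrangians. The symplectic form makes them dual to each other. So one of them is uniformly contracted and the other is uniformly expanded, at an exponential rate $\kappa_0$ independent of the geodesic.

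Given $\gamma$, choose such a geodesic with $\gamma_0$ and $\gamma_k$, $k\geq0$, at bounded distance from $1$ and $\gamma$ respectively. Then $k$ equals the word length of $\gamma$ up to a bounded error. Let $n$ be a nonzero integer vector. The contracted component of $\gamma_in$ has norm at most $Ce^{-\kappa_0i}|n|$, whereas $|\gamma_in|\geq1$. So at some time $i_0\leq C(1+\log|n|)$ the expanded component has norm at least $1/2$. It follows that
\[
|\gamma n|\geq ce^{\kappa_0(k-i_0)}\geq ce^{\kappa_0k}|n|^{-C},
\]
and this is trivially true also when $k<i_0$. Taking $|n|=1$ shows that $\Gamma$ is undistorted. Moreover $\|\gamma\|\leq Ce^{Ck}$, and $\gamma^*$ is conjugate to $\gamma$ by a fixed element of $\GL(2g,\ZZ)$. Hence \eqref{PM} holds.

In both cases the last assertion follows from Theorem~\ref{A}.\qed

\subsection{Proof of Theorem \ref{C}}
The first assertion is Theorem~\ref{main} for $\alpha_0=\rho\times\beta$. Proposition~\ref{cocycle} reduces the extensions \eqref{ext} to this case.

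Finally, suppose that $-I\in\Gamma$ and $\beta(-I)=id$, and consider the conjugated action \eqref{skew}, which is $C^1$-close to $\rho\times\beta$. The map $\beta'(-I)$ is an involution $C^1$-close to the identity, so it is the identity. The function $t_{-I}$ is small, so it lifts to $\RR^d$. After conjugation by $(x,y)\mapsto(x-\frac12t_{-I}(y),y)$, the element $-I$ acts by $(x,y)\mapsto(-x,y)$. Since $-I$ is central, this forces $2t_s=0$ in $\TT^d$ for all $s\in S$. The functions $t_s$ are small, so they vanish, and the action is $\rho\times\beta'$.\qed

\end{document}
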